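\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand*{\A}{\mathcal A}
\newcommand*{\CC}{\mathcal C}
\newcommand*{\M}{\mathcal M}
\newcommand*{\Y}{\mathcal Y}
\newcommand*{\Z}{\mathcal Z}
\newcommand*{\G}{\mathcal G}
\newcommand*{\NN}{\mathcal N}
\newcommand*{\K}{\mathbb K}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Torus}{\mathbb T}
\newcommand*{\ep}{\varepsilon}
\newcommand*{\ov}{\overline}
\newcommand*{\Cred}{C^*_{\mathrm r}}
\newcommand*{\Cess}{C^*_{\mathrm{ess}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spn}{span}

\begin{document}
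\title[Generic classification of Fell bundles]{Generic classification of Fell bundles\\ by twisted étale groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every separable saturated Fell bundle over a countable inverse semigroup comes from a twisted étale groupoid, once it is stabilized and monotonically completed. No commutativity, nuclearity or amenability is assumed. When the unit fiber is antiliminal, the completed bundle is classified by an equivariant twist over a group bundle. As an application, all separable simple non-elementary C*-algebras have isomorphic regular monotone completions and isomorphic injective envelopes, and all their outer actions of a given countable group become cocycle conjugate there. We also reduce the simplicity problem for the essential C*-algebra of such a bundle to the classifying twist.
\end{abstract}

\maketitle
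\tableofcontents

\section{Introduction}

One of the best ways to understand an operator algebra is to find a dynamical system from which it can be rebuilt. Feldman and Moore \cite{FM} did this for von Neumann algebras with a Cartan subalgebra. Kumjian \cite{Kum} and Renault \cite{Ren} did it for C*-algebras, where the system is a twisted étale groupoid. Exel \cite{Ex} then allowed the Cartan subalgebra to be non-commutative. In place of the groupoid he found a \emph{Fell bundle over an inverse semigroup} $S$, a notion due to Sieben. This is a family $\A=\{A_s\}_{s\in S}$ of Banach spaces which multiply like the homogeneous parts of an $S$-graded C*-algebra.

Buss and Exel \cite{BE} proved that a saturated Fell bundle comes from a twisted étale groupoid if it is \emph{semi-abelian}, that is, if its fibers over idempotents are commutative. They proposed to view a general Fell bundle as a twisted groupoid whose unit space is non-commutative. The purpose of this paper is to remove the commutativity hypothesis from their theorem.

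This has a price. A Fell bundle over the trivial semigroup is an arbitrary C*-algebra, and the reduced C*-algebra of a non-abelian free group, for one, has no Cartan subalgebra \cite{LR}. The price we pay is to neglect meager sets. The tool for this is the \emph{regular monotone completion} $\ov A$ of Wright \cite{Wri} and Hamana \cite{H81}, which lies between $A$ and its injective envelope $I(A)$. For $A=C_0(X)$ it consists of the bounded Borel functions on $X$ modulo those with meager support. Meager sets are already neglected in the essential C*-algebras of non-Hausdorff groupoids and of Fell bundles \cite{EP,KM}, and the passage to $I(A)$ underlies recent work on simplicity of crossed products \cite{Bry,KS,GU}.

We extend the completion to Fell bundles. Our first main result, Theorem~\ref{thm:class}, classifies the completions of separable saturated bundles with antiliminal unit fiber. The elements of the completed bundle which commute with its unit fiber form a semi-abelian bundle. By \cite{BE} they define a twisted groupoid, and $S$ acts on it by conjugation. We prove that this is a complete invariant. Our second main result, Theorem~\ref{thm:model}, says that the stabilization of \emph{every} separable saturated Fell bundle has the same completion as the bundle of a second countable $S$-graded twisted étale groupoid.

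Already for trivial $S$ the conclusion is strong. Wright showed in 1976 that the completion of a separable simple unital infinite-dimensional C*-algebra is a type III AW*-factor which is not a von Neumann algebra; see \cite{SW} for the later theory. We prove that these factors are all isomorphic, and that so are the injective envelopes (Theorem~\ref{thm:unique}). We also prove that the completion is not injective (Proposition~\ref{prop:noninj}). We know of no earlier proof of either statement. When $S$ is a group we obtain an analogue of Ocneanu's classification of actions on the hyperfinite factor \cite{Ocn}, valid for all countable groups (Theorem~\ref{thm:actions}).

The closest earlier results are commutative. They are the generic hyperfiniteness theorem of Sullivan, Weiss and Wright \cite{SWW}, and its versions for cocycles and normalizers \cite{GKS}. Elliott's theorem on the Borel spectra of AF-algebras \cite{Ell} is close in spirit. Our invariant is modeled on the characteristic invariant of amenable groupoid actions on von Neumann algebras \cite{ST}. Our proofs combine a back-and-forth argument with a graded version of Glimm's construction of matrix units \cite{Gli}. They also use a version of the lemma of Connes \cite{Con} and Kishimoto \cite{Kis} on outer automorphisms.

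We end the applications with a criterion for the simplicity of the essential C*-algebra of the uncompleted bundle, in terms of the classifying twisted groupoid (Theorem~\ref{thm:ideals}). For group actions, related reductions to injective envelopes and relative commutants are due to Bryder \cite{Bry} and to Kennedy and Schafhauser \cite{KS}.

\section{Preliminaries}

\subsection{Monotone completions}

A unital C*-algebra $M$ is \emph{monotone complete} if every bounded increasing net in $M_{\mathrm{sa}}$ has a supremum. Then the maps $a\mapsto b^*ab$ are \emph{normal}, that is, they preserve these suprema, and the monotone closure of a unital C*-subalgebra is a C*-subalgebra \cite{KP,SW}.

Such an $M$ is an AW*-algebra, and we use its theory of projections freely \cite{Ber}. In particular we use spectral projections, central supports $c(p)$, the parallelogram law and the Schröder--Bernstein theorem. Partial isometries with orthogonal sources and orthogonal ranges can be added. If there are no nonzero abelian projections, every projection is the sum of two equivalent ones. We call $p$ \emph{full} if $c(p)=1$.

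Let $A^1$ be $A$ if $A$ is unital, and its unitization otherwise. By \cite{H81} there is a monotone complete algebra $\ov A\supseteq A^1$, unique up to a unique isomorphism fixing $A$, which is the monotone closure of $A^1$ and satisfies
\begin{equation}\label{eq:dense}
x=\sup\{a\in A^1_{\mathrm{sa}}: a\le x\}\quad\text{for all }x\in\ov A_{\mathrm{sa}}.
\end{equation}
One has $I(\ov A)=I(A)$. For a closed ideal $J$ of $A$, the supremum $z_J$ of the supports of its elements is a central projection. Moreover $\ov J=z_J\ov A$ and $z_{J\cap J'}=z_Jz_{J'}$, and the multiplier algebra of $J$ is the idealizer of $J$ in $\ov J$. In particular $\ov A$ contains the local multiplier algebra of $A$. For these facts see \cite{H81,H82,AF}.

We need a way to recognize $\ov A$. For projections $p,q\in M$ write $q\le_\ep p$ if $\|(1-p)q\|<\ep$. If this holds with $\ep\le1$, then $pq(qpq)^{-1/2}$ is a partial isometry in $C^*(p,q)$ from $q$ onto a projection $q'$ with
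\begin{equation}\label{eq:move}
q'\le p,\qquad \|q-q'\|<\ep .
\end{equation}

\begin{definition}
A set $Q$ of nonzero projections in $M$ is a \emph{base} if, for every nonzero projection $p$ and every $\ep>0$, some $q\in Q$ satisfies $q\le_\ep p$. A C*-subalgebra $C\subseteq M$ is \emph{thick} if, for all such $p$ and $\ep$, there is $c\in C$ with $\|c\|=1$ and $\|(1-p)c\|<\ep$.
\end{definition}

Given such a $c$, the support $q$ of $(cc^*-\frac14)_+$ satisfies $q\le 4cc^*$, so $q\le_{2\ep}p$. Hence $C$ is thick if and only if the supports of its nonzero positive elements form a base. A separable thick subalgebra yields a countable base. By \eqref{eq:move}, if $M$ has a countable base, then so do its corners.

\begin{proposition}\label{prop:thick}
Every C*-algebra $A$ is thick in $\ov A$. Conversely, if $M$ has a countable base and $C$ is thick in $M$, then $M=\ov C$.
\end{proposition}

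\begin{proof}
Let $p\in\ov A$ be a nonzero projection and let $\delta>0$. By \eqref{eq:dense} there is $a\in A^1_{\mathrm{sa}}$ with $a\le p$ and $a\not\le1-\delta$. Let $b$ be $(a-1+\delta)_+$, normalized. Then $b(1-p)b\le b(1-a)b\le\delta$. Multiplying $b$ on the right by a suitable contraction in $A$ loses arbitrarily little norm. So $A$ is thick.

For the converse we first check \eqref{eq:dense}. Suppose that $y$ dominates every $c\in C^1_{\mathrm{sa}}$ below $x$, but that $x\not\le y$. Take a spectral projection of $x-y$, and then one of the compression of $x$ to it. This gives a projection $p\ne0$, a real number $t$ and $\delta>0$ with $pxp\ge(t+2\delta)p$ and $pyp\le(t-2\delta)p$. By thickness there is $b\in C_+$ of norm one whose support $q$ satisfies
\[
qxq\ge(t+\delta)q,\qquad qyq\le(t-\delta)q .
\]
For large $R$ we have $(t+R)b-R\le tq-R(1-q)\le x$, and hence $(t+R)b-R\le y$. A state taking the value $1$ on $b$ now gives $t\le t-\delta$, a contradiction.

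Let $N$ be the monotone closure of $C^1$. Let $p_0\in M$ be a projection and let $0<\ep<\frac1{10}$. It remains to approximate $p_0$ by a projection of $N$. Let $(q_n)_{n\ge1}$ be a base. We construct orthogonal projections $g_n\in N$ and projections $p_n\in M$ with $\|p_n-p_{n-1}\|\le 4\cdot2^{-n}\ep$, such that each of $g_1,\dots,g_n$ lies under $p_n$ or under $1-p_n$.

At step $n$ put $r=1-\sum_{j<n}g_j$ and $\delta=2^{-n}\ep$. If $\|rq_n\|<0.9$, take $g_n=0$ and $p_n=p_{n-1}$. Otherwise one of the projections $rp_{n-1}$ and $r(1-p_{n-1})$ has product of norm greater than $0.4$ with $q_n$. It therefore dominates a projection $h\neq0$ with $hq_nh\ge0.16\,h$. By thickness and \eqref{eq:move} there is a nonzero projection $g_n\in N$ with $g_n\le r$ and $g_n\le_\delta h$. Then $\|q_ng_n\|>0.1$. By \eqref{eq:move} again, a unitary $u\in1+rMr$ with $\|u-1\|\le2\delta$ conjugates a subprojection of $h$ onto $g_n$. Put $p_n=up_{n-1}u^*$.

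Suppose that $r_\infty=1-\sum g_n$ is nonzero, and pick $n$ with $q_n\le_{0.1}r_\infty$. Then step $n$ was of the second kind and yet $\|q_ng_n\|<0.1$, which is impossible. So $\sum g_n=1$. Thus $\lim p_n$ is the sum of those $g_n$ which it dominates. It belongs to $N$ and is within $4\ep$ of $p_0$.
\end{proof}

Recall that $A$ is \emph{antiliminal} if it has no nonzero commutative hereditary subalgebra.

\begin{lemma}\label{lem:compare}
Suppose that $M$ has a countable base.
\begin{enumerate}
\item[\textup{(i)}] If $(q_n)$ is an infinite orthogonal sequence of projections with $c(q_n)\ge p$ for all $n$, then $p\precsim\sum q_n$.
\item[\textup{(ii)}] If $M$ has no nonzero abelian projections, then $p\sim c(p)$ for every projection~$p$.
\item[\textup{(iii)}] If $A$ is antiliminal, then $\ov A$ has no nonzero abelian projections.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(b_n)$ be a base of $pMp$ and choose $0\ne r_n\le b_n$ with $r_n\precsim q_n$. No $b_n$ satisfies $b_n\le_1p-\bigvee r_m$, so $\bigvee r_m=p$. By the parallelogram law the projections $\bigvee_{m\le n}r_m-\bigvee_{m<n}r_m$ are subequivalent to $q_n$. Their sum is $p$.

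(ii) Repeated halving gives orthogonal $q_n\le p$ with $c(q_n)=c(p)$. So $c(p)\precsim p$ by~(i).

(iii) If $p\ne0$ is abelian, take a nonzero $b\in A_+$ with support $q\le_1p$. Then $q\precsim p$ is abelian, so $\ov{bAb}$ is commutative.
\end{proof}

\subsection{Completions of Fell bundles}

Throughout, $S$ is a countable inverse semigroup with a unit $1$. If there is none we adjoin one, and take as its fiber the C*-algebra of the restriction of the bundle to the idempotents.

The fibers of a Fell bundle $\A$ embed isometrically in $C^*(\A)$ \cite{Ex}. So we treat them as closed subspaces of one C*-algebra, with
\[
A_sA_t\subseteq A_{st},\qquad A_s^*=A_{s^*},\qquad A_s\subseteq A_t\ \text{ for }s\le t .
\]
A \emph{sub-bundle} is a family of closed subspaces with the same three properties. An \emph{isomorphism} is a family of linear bijections $A_s\to A'_s$ respecting products, adjoints and inclusions; it is automatically isometric. We call $\A$ \emph{separable} if its fibers are, and \emph{saturated} if $A_sA_t$ always spans a dense subspace of $A_{st}$. We write $A$ for $A_1$, and likewise for other bundles.

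\begin{definition}
A Fell bundle $\M=\{M_s\}_{s\in S}$ is \emph{complete} if
\begin{enumerate}
\item[(i)] $M$ is monotone complete and has a countable base;
\item[(ii)] $M_e=z_eM$ for a central projection $z_e$, for each idempotent $e$;
\item[(iii)] each $M_s$ contains an element $u_s$ with $u_s^*u_s=z_{s^*s}$ and $u_su_s^*=z_{ss^*}$.
\end{enumerate}
It is \emph{of type III} if, in addition, $M$ has no nonzero abelian projections. A sub-bundle $\CC=\{C_s\}_{s\in S}$ is \emph{thick} if $C_1$ is thick in $M$ and $C_sMq\ne0$ for all $s$ and all nonzero projections $q\le z_{s^*s}$. We then call $\M$ a \emph{completion} of $\CC$.
\end{definition}

In a complete bundle $M_s=u_sM=Mu_s$ and $u_sz_eu_s^*=z_{ses^*}$. If $\CC$ is thick, then
\begin{equation}\label{eq:J}
\spn MC_sM=u_sJ_s
\end{equation}
for an algebraic two-sided ideal $J_s$ of $z_{s^*s}M$. Every nonzero projection $q\le z_{s^*s}$ dominates a nonzero projection in $J_s$, namely a spectral projection of some $qa^*c^*caq\neq0$ with $c\in C_s$ and $a\in M$.

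\begin{proposition}\label{prop:extend}
Let $\M$ and $\M'$ be completions of $\CC$ and $\CC'$. Every isomorphism $\Phi\colon\CC\to\CC'$ extends to an isomorphism $\M\to\M'$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:thick}, $\Phi$ extends to an isomorphism $M\to M'$. It takes $z_e$ to $z_e'$, because $z_e$ is the supremum of the central supports of the elements of $C_e$. Call $x\in M_s$ and $x'\in M_s'$ \emph{partners} if
\[
\Phi(c^*ax)=\Phi(c)^*\Phi(a)x'\quad\text{for all }c\in C_s,\ a\in M.
\]
It is enough to check this for $a=1$. Indeed, it then holds for $a\in C_1+\C1$. By polarization both sides are linear combinations of normal positive maps of $a$, and $M$ is the monotone closure of $C_1+\C1$. The relation is linear and is symmetric in the two bundles. The element $\Phi(c)$ is a partner of $c$. If $x'$ is a partner of $x$, then $\Phi(a)x'\Phi(b)$ is a partner of $axb$.

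Let $(p_k)$ be a maximal orthogonal family of nonzero projections in $J_s$, so that $\sum p_k=z_{s^*s}$. If $C_s^*Mx=0$, then $p_ku_s^*x=0$ for all $k$, so $x=0$. Hence partners are unique.

By \eqref{eq:J} each $u_sp_k$ has a partner $y_k$, and $y_k^*y_l=\delta_{kl}\Phi(p_k)$. Adding the partial isometries $u_s'^*y_k$ in $M'$ gives $u'\in M_s'$ with $u'^*u'=z'_{s^*s}$ and $u'\Phi(p_k)=y_k$. This $u'$ is a partner of $u_s$, as one sees by multiplying on the right by $\Phi(p_k)$. By symmetry we obtain bimodule bijections $\Phi\colon M_s\to M'_s$, and they satisfy $\Phi(y^*x)=\Phi(y)^*\Phi(x)$.

Let $s\le t$ and $x\in M_s$. The partner $x'$ of $x$ in $M'_t$ satisfies $x'=x'z'_{s^*s}\in M_s'$. Since $C_s\subseteq C_t$, it is also the partner of $x$ in $M'_s$. So inclusions are respected.

Let $y\in M_t$, $c\in C_s$ and $d\in C_{st}$. Then $c^*d\in C_t$, so $\Phi(d^*cy)=\Phi(d)^*\Phi(c)\Phi(y)$. Thus $\Phi(xy)=\Phi(x)\Phi(y)$ for $x\in C_s$ and all $y$, and hence for $x\in u_sJ_s$. For general $x\in M_s$, apply this to $u_sp_ku_s^*x$ and use $\sum u_sp_ku_s^*=z_{ss^*}$. Finally $\Phi(x^*)\Phi(y)=\Phi(x^*y)=\Phi(x)^*\Phi(y)$ for all $x,y\in M_s$, so $\Phi(x^*)=\Phi(x)^*$.
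\end{proof}

So a completion of $\A$ is unique if it exists, and we denote it by $\ov\A$. Let $\K$ be the algebra of compact operators on $\ell^2(\mathbb N)$.

\begin{proposition}\label{prop:exist}
Let $\A$ be separable and saturated. Then $\A\otimes\K$ has a completion. If $A$ is antiliminal, then $\A$ has a completion, which is of type III and isomorphic to $\ov{\A\otimes\K}$.
\end{proposition}

\begin{proof}
First replace $\A$ by $\A\otimes\K$. As in \cite{BE2}, we view it as a twisted action. Put $M=\ov A$ and $z_e=z_{A_e}$, and let $1_e\in C^*(\A)^{**}$ be the unit of $A_e^{**}$. Let
\[
U_s=\{u\in C^*(\A)^{**}: u^*u=1_{s^*s},\ uA_{s^*s}=A_s\}.
\]
An imprimitivity bimodule between separable stable C*-algebras is induced by an isomorphism \cite{BGR}, so $U_s\ne\emptyset$. Saturation gives $U_sU_t\subseteq U_{st}$ and $U_s^*=U_{s^*}$. The set $U_e$ is the group of unitary multipliers of $A_e$, so it may also be viewed inside $z_eM$. The group $U_{ss^*}$ acts freely and transitively on $U_s$.

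For $u\in U_s$ the isomorphism $\Ad u\colon A_{s^*s}\to A_{ss^*}$ extends to $\beta_u\colon z_{s^*s}M\to z_{ss^*}M$. We extend it further by zero to $M$. By uniqueness of extensions, $\beta_u\beta_v=\beta_{uv}$, and $\beta_g=\Ad g$ for $g\in U_e$.

Let $M_s$ be the set of classes $[a,u]$, with $a\in z_{ss^*}M$ and $u\in U_s$, where $[ag,u]=[a,gu]$ for $g\in U_{ss^*}$. For any fixed $u$ this is a copy of the Banach space $z_{ss^*}M$. Define
\[
[a,u][b,v]=[a\beta_u(b),uv],\qquad [a,u]^*=[\beta_{u^*}(a^*),u^*].
\]
For $s\le t$ and $u\in U_t$, send $[a,1_{ss^*}u]\in M_s$ to $[a,u]\in M_t$. These operations respect the identifications, since $\beta_u(g)=ugu^*$ for multipliers $g$. The Fell bundle axioms follow from the two identities for $\beta$. The bundle is complete, with $u_s=[z_{ss^*},u]$, and $x\mapsto[xu^*,u]$ embeds $\A$ as a thick sub-bundle.

Now return to the original $\A$, and let $\M=\ov{\A\otimes\K}$. The projection $p=1\otimes e_{11}\in M$ is full. If $A$ is antiliminal, then $p\sim1$ by Lemma~\ref{lem:compare}. So $p\M p\cong\M$, and $p\M p$ contains $\A$ as a thick sub-bundle.
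\end{proof}

\section{Complete Fell bundles and their twisted groupoids}

Throughout this section $\M$ is a complete Fell bundle of type III.

\subsection{The commutant bundle}\label{sec:commutant}

\begin{definition}
The \emph{commutant bundle} of $\M$ is the sub-bundle $\Z$ with fibers
\[
Z_s=\{v\in M_s: av=va\text{ for all }a\in M\}.
\]
The \emph{conjugation action} of $S$ consists of the maps $\Ad_s\colon Z_t\to Z_{sts^*}$ given by $v\mapsto u_svu_s^*$. An isomorphism of commutant bundles is \emph{equivariant} if it intertwines these maps.
\end{definition}

Since $M_s=u_sM$, the map $\Ad_s$ does not depend on the choice of $u_s$, and
\begin{equation}\label{eq:Ad}
xv=\Ad_s(v)x\quad\text{for all }x\in M_s,\ v\in Z_t .
\end{equation}

The unit fiber $Z$ is the center of $M$, so $\Z$ is semi-abelian. It is rarely saturated, but this is easily remedied. For $v\in Z_s$, the elements $v^*v$ and $vv^*$ lie in $Z$ and commute with $v$. So $(v^*v)^2=v^*v\,vv^*=(vv^*)^2$, and they are equal. Consider the pairs $(s,v^*v)$, where $v\in Z_s$ is a partial isometry. They form an inverse semigroup under coordinatewise multiplication. Over it the spaces $Z_sv^*v=vZ$ form a saturated semi-abelian Fell bundle, and by spectral theory their union for fixed $s$ is dense in $Z_s$.

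By \cite[Section~3]{BE}, this is the bundle of sections of a Fell line bundle $L$ over an étale groupoid $\NN$. Its unit space is the spectrum $X$ of $Z$. Inside the groupoid of germs $S\ltimes X$ we have
\[
\NN=\{[s,x]: (v^*v)(x)\ne0\text{ for some }v\in Z_s\}.
\]
This is an open normal bundle of isotropy subgroups, and the maps $\Ad_s$ lift the conjugation action of $S\ltimes X$ on $\NN$ to $L$. Thus the commutant bundle with its action is the same thing as an equivariant twisted groupoid $(\NN,L)$.

\subsection{Compression and orthogonalization}

\begin{lemma}\label{lem:excise}
Let $b\in M_t$, let $q\in M$ be a nonzero projection and let $\ep>0$. There are a nonzero projection $f\le q$ and $v\in Z_t$ with $\|fbf-vf\|<\ep$.
\end{lemma}

\begin{proof}
Let $\delta$ be the infimum of $\|fbf\|$ over all nonzero projections $f\le q$. If $\delta=0$, take $v=0$. Otherwise put $\eta=\frac1{10}$ and choose $0\neq r\le q$ with $\|rbr\|\le(1+\eta)\delta$. Let $b_0=\delta^{-1}rbr$. Then $\|b_0f\|\ge1$ and $\|b_0^*f\|\ge1$ for all nonzero projections $f\le r$. Taking spectral projections gives $b_0^*b_0\ge r$ and $b_0b_0^*\ge r$. So $u=b_0|b_0|^{-1}\in M_t$ satisfies $u^*u=uu^*=r$ and $\|u-b_0\|\le\eta$.

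Let $p\le r$ be a projection. For $0\ne f\le p$ we have $\|puf\|\ge\|fuf\|\ge1-\eta$. Hence $pu^*pup\ge(1-\eta)^2p$, so that $\|(r-p)up\|^2\le2\eta$. The same applies to $r-p$, whence $\|up-pu\|\le\sqrt{2\eta}$. Every positive contraction is a limit of convex combinations of projections. So the automorphism $\Ad u$ of $rMr$ satisfies
\[
\|\Ad u-\mathrm{id}\|\le4\sqrt{2\eta}<2 .
\]
Such an automorphism is the exponential of a *-derivation \cite{KR}, and derivations of AW*-algebras are inner \cite{Ole}. Therefore $u=gv_0$, where $g$ is a unitary in $rMr$ and $v_0\in rM_tr$ commutes with $rMr$.

Choose $k\in M$ with $k^*k=r$ and $kk^*=c(r)$. Then $v=kv_0k^*$ lies in $Z_t$, and $vr=k^*vk=v_0$. So $rbr=av$ with $a=\delta g|b_0|\in rMr$. Take a spectral projection of the real part of $a$, and then one of the compressed imaginary part. This gives $0\ne f\le r$ and $\lambda\in\C$ with $\|faf-\lambda f\|<\ep$. Then $\|fbf-\lambda vf\|<\ep$.
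\end{proof}

The estimate persists when $f$ is replaced by a subprojection. So the lemma applies to finitely many elements at once.

\begin{lemma}\label{lem:GS}
Let $a_i\in M_{r_i}$ for $i=1,\dots,n$, let $q\ne0$ be a projection and let $\ep>0$. There are a nonzero projection $f\le q$, finitely many $x_j\in M_{t_j}$, and elements $v_{ij}\in Z_{t_j^*r_i}$, such that $1-\sum_jx_jx_j^*$ is full and
\[
x_j^*x_l=\delta_{jl}f,\qquad \Big\|a_if-\sum_jx_jv_{ij}\Big\|<\ep .
\]
\end{lemma}

\begin{proof}
The displayed conditions persist when $f$ is replaced by a subprojection $f'$ and each $x_j$ by $x_jf'$. We call this \emph{shrinking}. We obtain these conditions by induction on $n$, starting with $f=q$ and no $x_j$.

Let $a\in M_t$ be the next element. By Lemma~\ref{lem:excise} we can shrink $f$ so that each $x_j^*af$ is as close as we like to $v_jf$, for some $v_j\in Z_{t_j^*t}$. With $p=\sum x_jx_j^*$ we may thus assume that $\|paf-\sum x_jv_j\|<\ep/2$. Put $b=(1-p)af\in M_t$. If $b=0$ we are done. Otherwise let $f'\ne0$ be a spectral projection of $|b|$ on which $|b|$ is invertible and within $\ep/2$ of $\|b\|$. Shrink to $f'$ and adjoin $x=b|b|^{-1}f'\in M_t$, whose range is orthogonal to $p$. Its coefficient is $\|b\|z_{t^*t}$ for $a$, and $0$ for the earlier elements.

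Finally write $f=f'+f''$ with $f'\sim f''$, and shrink to $f'$. The projection $1-\sum x_jf'x_j^*$ dominates $x_jf''x_j^*\sim x_jf'x_j^*$ for every $j$. So it is full.
\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{type} is a finite family $(s_i)_{i\in I}$ in $S$ with a distinguished index $0$ such that $s_0=1$. A \emph{frame} of this type is a family $w=(w_i)_{i\in I}$ with
\[
w_i\in M_{s_i},\qquad w_i^*w_j=\delta_{ij}z_{s_i^*s_i},\qquad \sum_iw_iw_i^*=1 .
\]
\end{definition}

If $y$ is a frame of type $(t_k)$, then $wy=(w_iy_k)$ is a frame of type $(s_it_k)$.

\begin{lemma}\label{lem:frame}
Frames of every type exist. More precisely, let $(s_i)_{i\in I}$ be a type and let $I'\subseteq I\setminus\{0\}$. Let $f$ be a projection and let $x_i\in M_{s_i}$, for $i\in I'$, satisfy $x_i^*x_j=\delta_{ij}f$. Suppose that $r=1-\sum x_ix_i^*$ is full. Then there are a frame $w$ of this type and $k\in M$ with $kk^*=c(f)$ and $x_i=w_ik$ for $i\in I'$.
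\end{lemma}

\begin{proof}
Choose $k$ with $k^*k=f$ and $kk^*=c(f)$. For $i\in I'$ put $d_i=z_{s_i^*s_i}-c(f)$. For $i\notin I'$ put $d_i=z_{s_i^*s_i}$ and $x_i=0$. By halving, split $r$ into full projections $r_i$, $i\in I$. Put $p_i=r_i\Ad_{s_i}(d_i)$ for $i\ne0$, and $p_0=r-\sum_{i\ne0}p_i\ge r_0$. The central support of $p_i$ is $\Ad_{s_i}(d_i)$, which is the range of $u_{s_i}d_i$. By Lemma~\ref{lem:compare} there is a partial isometry $b_i\in M_{s_i}$ from $d_i$ onto $p_i$. Take $w_i=x_ik^*+b_i$.
\end{proof}

To a frame $w$ of type $(s_i)$ we attach the spaces
\[
C_s(w)=\Big\{\sum_{i,j}w_iv_{ij}w_j^*: v_{ij}\in Z_{s_i^*ss_j}\Big\}\subseteq M_s .
\]
The coefficients of $a\in C_s(w)$ are recovered as $v_{ij}=w_i^*aw_j$. Products and adjoints are computed by the usual matrix formulas. So these spaces form a sub-bundle $\CC(w)$, which depends up to isomorphism only on $\Z$ and on the type.

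If $y$ is a frame of type $(t_k)$, then inserting $1=\sum y_ky_k^*$ and using \eqref{eq:Ad} gives
\begin{equation}\label{eq:refine}
w_ivw_j^*=\sum_k(w_iy_k)\Ad_{t_k^*}(v)(w_jy_k)^* .
\end{equation}
Hence $\CC(w)\subseteq\CC(wy)$, and this inclusion depends only on the types and on the conjugation action.

\begin{proposition}\label{prop:capture}
Let $w$ be a frame, let $q\ne0$ be a projection, and let $s\in S$ and $\ep>0$. There are a frame $y$ whose type contains $s$, a nonzero projection $f\le q$, and $c\in C_1(wy)$ with $\|c-f\|<\ep$.
\end{proposition}

\begin{proof}
Let $(s_i)$ be the type of $w$. Apply Lemma~\ref{lem:GS} to the elements $w_i^*\in M_{s_i^*}$. We get $f\le q$, elements $x_j\in M_{t_j}$ and coefficients $v_{ij}\in Z_{(s_it_j)^*}$. The element
\[
\xi=\sum_{i,j}w_ix_jv_{ij}
\]
is as close as we wish to $\sum_iw_iw_i^*f=f$. So we may assume that $c=\xi\xi^*$ is within $\ep$ of $f$.

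Enlarge $(t_j)$ to a type by adjoining $1$ and $s$. Lemma~\ref{lem:frame} gives a frame $y$ of this type with $x_j=y_jk$ and $kk^*=c(f)$. The $v_{ij}$ commute with $k$, so
\[
c=\sum_{i,j,i',j'}(w_iy_j)\,c(f)v_{ij}v_{i'j'}^*\,(w_{i'}y_{j'})^* .
\]
The middle factor lies in $Z_{(s_it_j)^*s_{i'}t_{j'}}$. Hence $c\in C_1(wy)$.
\end{proof}

\subsection{The classification}

\begin{proposition}\label{prop:exhaust}
Let $\M$ and $\M'$ be complete of type III. There are frames $y^{(n)}$ in $\M$ and $y'^{(n)}$ in $\M'$, of the same type for each $n$, with the following property. Put $w^{(n)}=y^{(1)}\cdots y^{(n)}$ and $w'^{(n)}=y'^{(1)}\cdots y'^{(n)}$. Then the norm closures of $\bigcup_n\CC(w^{(n)})$ and $\bigcup_n\CC(w'^{(n)})$ are thick in $\M$ and $\M'$.
\end{proposition}

\begin{proof}
Enumerate $S$. Enumerate bases $(q_m)$ of $M$ and $(q_m')$ of $M'$ so that each member occurs infinitely often. Start with the frames consisting of $1$ alone.

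At step $n=2m-1$ choose $y^{(n)}$ by Proposition~\ref{prop:capture}, applied to $w^{(n-1)}$, to $q_m$, to the $m$-th element of $S$ and to $\ep=1/m$. Let $y'^{(n)}$ be any frame of the same type in $\M'$. At step $n=2m$ exchange the roles of the two bundles.

The unit fibers of the closures are then thick. Every $s\in S$ occurs in the type of some $w=w^{(n)}$, say as $s_i$. Then $w_iw_0^*\in C_s(w)$, and $(w_iw_0^*)w_0=w_i$ has source $z_{s^*s}$. This gives the remaining condition for thickness, and the same argument applies in $\M'$.
\end{proof}

\begin{theorem}\label{thm:class}
Let $\M$ and $\M'$ be complete Fell bundles of type III over $S$. Every equivariant isomorphism between their commutant bundles extends to an isomorphism $\M\to\M'$.

In particular, let $\A$ and $\A'$ be separable saturated Fell bundles over $S$ with antiliminal unit fibers. Then $\ov\A\cong\ov{\A'}$ if and only if the commutant bundles of $\ov\A$ and $\ov{\A'}$ are equivariantly isomorphic.
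\end{theorem}

\begin{proof}
Let $\Phi\colon\Z\to\Z'$ be an equivariant isomorphism, and take frames as in Proposition~\ref{prop:exhaust}. The formula
\[
\sum_{i,j} w_i^{(n)}v_{ij}\,(w_j^{(n)})^*\longmapsto\sum_{i,j} w_i'^{(n)}\Phi(v_{ij})\,(w_j'^{(n)})^*
\]
defines an isomorphism $\CC(w^{(n)})\to\CC(w'^{(n)})$, which for $n=0$ is $\Phi$. By \eqref{eq:refine} and equivariance, each of these isomorphisms extends the previous one. They are isometric, so they define an isomorphism between thick sub-bundles. Now apply Proposition~\ref{prop:extend}.

Conversely, an isomorphism $\M\to\M'$ restricts to an equivariant isomorphism of commutant bundles. So the last assertion follows from Proposition~\ref{prop:exist}.
\end{proof}

\section{Groupoid models}

Let $L$ be a Fell line bundle over an étale groupoid $\G$, not necessarily Hausdorff. An \emph{$S$-grading} of $\G$ (compare \cite{BM}) is an open cover $\{\G_s\}_{s\in S}$ with
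\[
\G^{(0)}\subseteq\G_1,\qquad\G_s\G_t\subseteq\G_{st},\qquad\G_s^{-1}=\G_{s^*},\qquad\G_s\subseteq\G_t\ \text{ for }s\le t .
\]
Consider the closed span in $\Cred(\G,L)$ of the continuous compactly supported sections over open bisections contained in $\G_s$. These spaces form a Fell bundle $\CC(\G,L)$ over $S$, which need not be saturated. The bundles of \cite{BE} are obtained when the $\G_s$ are bisections.

\begin{proposition}\label{prop:groupoid}
Let $\CC$ be a separable Fell bundle over $S$, and let $D$ be a Cartan subalgebra of $C_1$ which is generated by projections. Suppose that each $C_s$ is the closed span of partial isometries $w$ with $wDw^*\cup w^*Dw\subseteq D$. Then $\CC\cong\CC(\G,L)$ for a second countable $S$-graded étale groupoid $\G$, in which $\G_1$ is the Weyl groupoid of $(C_1,D)$.
\end{proposition}

\begin{proof}
Let $T$ consist of $(1,D)$ and of the pairs $(s,wD)$, with $w\in C_s$ as in the statement. Since $wD=Dw$, we can multiply pairs coordinatewise. A normalizer in $C_1$ which acts trivially on the spectrum of $D$ belongs to $D$, by maximality. It follows that the idempotents of $T$ are $(1,D)$ and the pairs $(e,pD)$ in $T$ with $e$ idempotent and $p\in D$ a projection. So $T$ is an inverse semigroup. It also follows that $wD=w'D$ whenever $w,w'\in C_s$ and $\|w-w'\|<\frac12$. So $T$ is countable.

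The second coordinates form a saturated semi-abelian Fell bundle over $T$, whose idempotent part generates $D$. By \cite[Section~3]{BE} there are a groupoid of germs $\G$, a Fell line bundle $L$, and a Gelfand map $a\mapsto\hat a$. This map respects the operations and identifies the fiber over $\tau\in T$ with the $C_0$-sections of $L$ over a bisection $\mathcal O_\tau$. Let $\G_s$ be the union of the $\mathcal O_\tau$ for which $\tau$ has first coordinate $s$. This is an $S$-grading.

Two elements $(1,wD)$ and $(1,w'D)$ have the same germ at $x$ exactly when $wpD=w'pD$ for some projection $p\in D$ with $p(x)=1$. So the restriction of $L$ to $\G_1$ is the Weyl twist of $(C_1,D)$. By \cite{Ren} the Gelfand map extends to an isomorphism from $C_1$ onto $\Cred(\G_1,L)\subseteq\Cred(\G,L)$.

Now let $a=\sum a_k\in C_s$, with $a_k\in w_kD$. Then $(\sum\hat a_k)^*(\sum\hat a_k)$ is the image of $a^*a$. So $a\mapsto\sum\hat a_k$ is well defined and isometric. By a partition of unity its range is dense in the fiber of $\CC(\G,L)$ over $s$.
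\end{proof}

\begin{theorem}\label{thm:model}
Let $\A$ be any separable saturated Fell bundle over $S$. There are a second countable $S$-graded étale groupoid $\G$ with totally disconnected unit space, and a Fell line bundle $L$ over $\G$, such that
\[
\ov{\A\otimes\K}\cong\ov{\CC(\G,L)} .
\]
Moreover, $\G_1$ is Hausdorff and principal, and $\Cred(\G_1,L)$ is an AF-algebra. If $A$ is antiliminal, then $\K$ may be omitted.
\end{theorem}

\begin{proof}
Let $\M=\ov{\A\otimes\K}$. It suffices to find a thick sub-bundle $\CC$ as in Proposition~\ref{prop:groupoid}, with $C_1$ an AF-algebra and $D$ a diagonal in the sense of \cite{Kum}. The supremum of the abelian projections of $M$ is central, and it commutes with every $u_s$. So $\M$ is the direct sum of a bundle of type III and a bundle whose unit fiber is of type I. We treat the two summands separately.

In both cases we use the following remark. Consider a semi-abelian bundle whose unit fiber is an AW*-algebra. By spectral theory each of its elements is a limit of linear combinations of partial isometries in the same fiber. In the unit fiber these may be taken to be projections. By closing off countably many times, any countable set of elements lies in a separable sub-bundle $\Y$ which has these two properties as well.

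\medskip\noindent\emph{Type III.}
Take frames $w^{(n)}$ as in Proposition~\ref{prop:exhaust}. Its proof involves only countably many coefficients from $\Z$. Choose $\Y\subseteq\Z$ as above, containing these coefficients and all $z_e$, and invariant under all $\Ad_s$. Let $\CC^n\subseteq\CC(w^{(n)})$ consist of the matrices with coefficients in $\Y$. Let $D^n\subseteq C_1^n$ consist of the diagonal matrices, whose entries lie in $Y_1$. Both sequences increase, by \eqref{eq:refine}. Let $\CC$ and $D$ be the closures of their unions. Then $\CC$ is separable and thick.

The fiber $C_s$ is the closed span of the elements $w_i^{(n)}v(w_j^{(n)})^*$, with $v$ a partial isometry. By \eqref{eq:refine}, at every later stage such an element is a matrix with at most one nonzero entry in each row and column. So it normalizes $D$.

The faithful expectations $C_1^n\to D^n$ which delete off-diagonal entries are compatible. They define an expectation $E\colon C_1\to D$, and $E(a)$ is the limit of $\sum_ip_i^{(n)}ap_i^{(n)}$, where $p_i^{(n)}\in D$ is the range of $w_i^{(n)}$. Hence $D$ is maximal abelian. The normalizers $b\in C_1$ described above satisfy $E(b^*ab)=b^*E(a)b$. So $\{a:E(a^*a)=0\}$ is an ideal. It meets every $C_1^n$ trivially and is therefore zero. The kernel of $E$ is the closed span of normalizers with square zero. Thus $D$ is a diagonal.

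To see that $C_1$ is AF, fix $w=w^{(n)}$ and finitely many normalizers $w_ivw_j^*\in C_1^n$. The projections $v^*v$ and $z_{s_i^*s_i}$ generate a finite partition of unity in $Y_1$. For each atom $p$, the projection $\sum w_ipw_i^*$ is central in $C_1^n$, and each $vp$ is zero or has source and range $p$. So these normalizers and $D^n$ generate a finite direct sum of matrix algebras over the commutative AF-algebras $Y_1p$.

\medskip\noindent\emph{Type I.}
Let $p$ be a full abelian projection. Each of the orthogonal full projections $1\otimes e_{nn}$ dominates a copy of $p$. By Lemma~\ref{lem:compare}(i) the sum of these copies is equivalent to $1$. So there are $k_n\in M$ with $k_n^*k_m=\delta_{nm}p$ and $\sum k_nk_n^*=1$. The abelian projections $u_spu_s^*$ and $pz_{ss^*}$ have the same central support, so they are equivalent. Hence $p\M p$ is complete, and it is semi-abelian.

Choose $\Y\subseteq p\M p$ as above, containing a base of $pMp$ and, for each $s$, a partial isometry in $pM_sp$ with source $pz_{s^*s}$. Let $C_s$ be the closed span of the spaces $k_nY_sk_m^*$. Then $\CC\cong\Y\otimes\K$, and we take $D=Y_1\otimes c_0$. Only the thickness of $C_1$ needs proof.

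A nonzero projection of $M$ dominates $xx^*$ for some partial isometry $x\ne0$ with $x^*x\le p$. The elements $x_n=k_n^*x$ lie in the commutative algebra $pMp$, and $\sum|x_n|^2=x^*x$. Given $\ep>0$, there are thus an integer $m$, scalars $\lambda_n$ and a nonzero projection $f\le x^*x$ with
\[
\sum_{n\le m}|x_n|^2f\ge(1-\ep^2)f,\qquad\|(x_n-\lambda_n)f\|\le\ep/m\quad(n\le m).
\]
Since $Y_1$ contains a base, we may take $f\in Y_1$. Then $\sum_{n\le m}\lambda_nk_nfk_1^*\in C_1$ is within $2\ep$ of the partial isometry $xfk_1^*\neq0$. So $C_1$ is thick.

\medskip
The last assertion of the theorem follows from Proposition~\ref{prop:exist}.
\end{proof}

\section{Applications: injective envelopes, group actions and ideals}

\subsection{Uniqueness of the completion and of the injective envelope}

\begin{theorem}\label{thm:unique}
Let $A$ and $B$ be nonzero separable antiliminal C*-algebras. Every isomorphism between the centers of $\ov A$ and $\ov B$ extends to isomorphisms $\ov A\cong\ov B$ and $I(A)\cong I(B)$.

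In particular, all nonzero separable prime antiliminal C*-algebras have isomorphic regular monotone completions and isomorphic injective envelopes. This includes every separable simple C*-algebra which is not an algebra of compact operators.
\end{theorem}

\begin{proof}
The first assertion is Theorem~\ref{thm:class} for $S=\{1\}$, together with $I(\ov A)=I(A)$. Suppose that $\ov A$ has a central projection $z\ne0,1$. Since $q\le_1z$ implies $q\le z$, thickness gives nonzero $a\in A\cap z\ov A$ and $b\in A\cap(1-z)\ov A$. Then $aAb=0$. So the center of $\ov A$ is $\C$ when $A$ is prime.
\end{proof}

The two algebras singled out by this theorem are different. The corresponding fact for the generic dynamics factor of \cite{SWW} is known; see \cite{SW}.

\begin{proposition}\label{prop:noninj}
If $A\neq0$ is separable, prime and antiliminal, then $\ov A$ is not injective.
\end{proposition}

\begin{proof}
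By Theorem~\ref{thm:unique} we may take $A$ to be the CAR algebra, with its usual subalgebras $F_n\cong\mathbb M_{2^n}$. Put $M=\ov A$. By thickness the minimal projections of the $F_n$ contain a countable base. List it as $r_1=r_2$, $r_3=r_4,\dots$, and let $\theta_k\in\{0,1\}$ be the parity of $k$.

We construct integers $0=n_0<n_1<\cdots$ and maps $T_k(x)=\frac1m\sum_{i\le m}b_i^*xb_i$ on $M$, where $b_i\in r_kF_{n_k}$ and $T_k(1)$ is a nonzero projection. We require the sets
\[
\Omega_k=\{x\in M: 0\le x\le1,\ \|T_j(x-\theta_j)\|\le\tfrac13\text{ for }j\le k\}
\]
to have the following property.
\begin{quote}
$(*)$ If $r$ is a minimal projection of $F_n$, with $n\ge n_k$, and $\theta\in\{0,1\}$, then $xr=\theta r$ for some $x\in\Omega_k$.
\end{quote}
This is clear for $k=0$. At step $k$ choose $l\ge n_{k-1}$ with $r_k\in F_l$, and a minimal projection $r'\le r_k$ of $F_l$. Put $n_k=2l+2$ and $m=2^{l+2}$. Let $e_{ij}$ be matrix units for $F_l'\cap F_{n_k}\cong\mathbb M_m$, and put $b_i=r'e_{i1}$.

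Let $r$ and $\theta$ be as in $(*)$, and write $F_n=F_l\otimes\mathbb M_m\otimes\mathbb M_{m'}$. The rank one projection $r$ lies under a projection $p=1\otimes p_0$, where $p_0$ has rank at most $2^l$. Take $x',x''\in\Omega_{k-1}$ with $x'r'=\theta_kr'$ and $x''r=\theta r$, and put
\[
x=px''p+(1-p)x'(1-p).
\]
Then $xr=\theta r$. Since $p$ commutes with $F_l$, we have $x\in\Omega_{k-1}$ and $-r'p\le r'(x-\theta_k)r'\le r'p$. The partial trace of $p_0$ over $\mathbb M_m$ has norm at most $2^l$. Hence $\|T_k(x-\theta_k)\|\le\|T_k(p)\|\le2^l/m=\frac14$. This proves $(*)$.

If $M$ were injective, there would be a conditional expectation $M^{**}\to M$. Apply it to a weak* cluster point of a sequence $x_k\in\Omega_k$. Since it is an $M$-bimodule map, we obtain $x\in\bigcap\Omega_k$. Using a spectral projection of $x$ and the base, we find $t\in[0,1]$ and an odd $k$ with $\|(x-t)r_k\|<\frac1{10}$. Then $|t-\theta_j|\le\frac13+\frac1{10}<\frac12$ for $j=k$ and $j=k+1$, which is impossible.
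\end{proof}

\subsection{Group actions}

Let $\alpha$ be an action of a countable group $\Gamma$ on a nonzero separable prime antiliminal C*-algebra $A$. It extends uniquely to an action $\ov\alpha$ on $\ov A$, and further to $I(A)$. The group
\[
\Lambda_\alpha=\{(g,u): g\in\Gamma,\ u\in\ov A\text{ unitary},\ \ov\alpha_g=\Ad u\}
\]
is a central extension by $\Torus$ of a normal subgroup of $\Gamma$. The group $\Gamma$ acts on it by $h\cdot(g,u)=(hgh^{-1},\ov\alpha_h(u))$.

\begin{theorem}\label{thm:actions}
Let $\alpha$ and $\beta$ be actions of any countable group $\Gamma$ on nonzero separable prime antiliminal C*-algebras $A$ and $B$. Then $\ov\alpha$ and $\ov\beta$ are cocycle conjugate if and only if there is an equivariant isomorphism $\Lambda_\alpha\to\Lambda_\beta$ which fixes $\Torus$ and preserves the first coordinate. In this case the actions on $I(A)$ and $I(B)$ are also cocycle conjugate. The condition holds whenever $A$ and $B$ are simple and both actions are outer.
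\end{theorem}

\begin{proof}
The semidirect product bundle $\{\ov A\delta_g\}_{g\in\Gamma}$ is complete of type III. Isomorphisms between such bundles are exactly cocycle conjugacies. The fiber $Z_g$ is $\C u^*\delta_g$ if $(g,u)\in\Lambda_\alpha$, and it is zero if $\ov\alpha_g$ is outer. The map $(g,u)\mapsto u^*\delta_g$ is multiplicative and equivariant. So the first assertion follows from Theorem~\ref{thm:class}. The second follows because isomorphisms extend uniquely to injective envelopes \cite{H79}.

Finally let $A$ be simple and $\alpha_g$ outer. By \cite[Lemma~1.1]{Kis}, every nonzero hereditary subalgebra of $A$ contains positive elements $x$ of norm one with $\|x\alpha_g(x)\|$ arbitrarily small. Suppose that $\ov\alpha_g=\Ad u$. Take a nonzero spectral projection $p$ of $u$ for a short arc, and a nonzero $b\in A_+$ with support $q\le_\ep p$ for a small $\ep$. Then $\alpha_g$ is close to the identity on the unit ball of $\ov{bAb}$, a contradiction. So $\Lambda_\alpha=\Torus$ for outer actions on simple algebras.
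\end{proof}

\subsection{Ideals}

Let $\A$ be separable and saturated, with $A$ antiliminal, and put $\M=\ov\A$. We recall the essential C*-algebra from \cite[Section~4]{KM}. There is a completely positive contractive $A$-bimodule map $E$ from $C^*(\A)$ to the local multiplier algebra of $A$, and hence to $M$. For $a\in A_s$ it is determined by two conditions: $E(a)z_e=az_e$ for all idempotents $e\le s$, and $E(a)$ is supported under the supremum of these $z_e$. The set $\{b:E(b^*b)=0\}$ is an ideal, and the quotient is $\Cess(\A)$. When $S$ is a group this is the reduced C*-algebra.

The same conditions describe $E$ for the bundle $\M$. Hence
\[
B:=\Cess(\A)\subseteq\widetilde B:=\Cess(\M).
\]
Let $P\subseteq\widetilde B$ be the closed span of the commutant bundle. The map $E$ restricts to the canonical expectation $P\to Z$, which is therefore faithful. So $P$ is the essential C*-algebra of the twisted groupoid $(\NN,L)$ of Section~\ref{sec:commutant}. An ideal $K$ of $P$ is \emph{invariant} if $u_sKu_s^*\subseteq K$ for all $s$. An ideal $J$ of $A$ is \emph{invariant} if $A_sJA_s^*\subseteq J$ for all $s$.

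\begin{lemma}\label{lem:local}
Let $b\in\widetilde B$, let $q\in M$ be a nonzero projection and let $\ep>0$. There are a nonzero projection $f\le q$ in $M$, and elements $b_0\in B$ and $v\in P$, with
\[
\|(b-b_0)f\|<\ep,\qquad\|fbf-vf\|<\ep .
\]
\end{lemma}

\begin{proof}
Both estimates pass to subprojections, so we may treat them separately. The second follows from Lemma~\ref{lem:excise}. Let $R$ be the set of $b$ for which the first can be achieved for all $q$ and $\ep$. It is a closed subspace containing $B$.

Let $a_\lambda$ increase to $a$ in $M$. Then $q(a-a_\lambda)q$ decreases to $0$. So for some $\lambda$ it has a nonzero spectral projection $f\le q$ on which it is small, and then $(a-a_\lambda)f$ is small. Thus $R\cap M_{\mathrm{sa}}$ is monotone closed. It contains $1$, the supremum of an approximate unit of $A$. Hence $M\subseteq R$.

Next let $b\in R$ and $x\in R\cap M_s$. We claim that $bx\in R$. If $xq=0$ there is nothing to do. Otherwise shrink $q$ so that $h=|xq|$ is invertible in $qMq$, and put $y=xh^{-1}$. Choose $0\ne g\le yy^*$ and $b_0\in B$ with $(b-b_0)g$ small. The range projection $f\le q$ of $h^{-1}y^*gy$ is nonzero and satisfies $xf=gxf$. So $bxf$ is close to $b_0xf$. Now shrink $f$ to approximate $x$. This proves the claim.

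It follows that $R$ contains $\spn MA_sM=u_sJ_s$. Let $x\in M_s$. Either $qz_{s^*s}=0$, and then $xq=0$, or $q$ dominates a nonzero projection $f\in J_s$, and then $xf\in u_sJ_s$. So $M_s\subseteq R$, and $R=\widetilde B$.
\end{proof}

\begin{theorem}\label{thm:ideals}
Let $\A$ be a separable saturated Fell bundle with $A$ nonzero and antiliminal. The following conditions on closed ideals are equivalent.
\begin{enumerate}
\item[\textup{(i)}] Every nonzero ideal of $\Cess(\A)$ meets $A$ nontrivially.
\item[\textup{(ii)}] Every nonzero ideal of $\Cess(\ov\A)$ meets $\ov A$ nontrivially.
\item[\textup{(iii)}] Every nonzero invariant ideal of $P=\Cess(\NN,L)$ meets $Z=C(\NN^{(0)})$ nontrivially.
\end{enumerate}
The algebra $\Cess(\A)$ is simple if and only if \textup{(iii)} holds and $A$ has no invariant ideals other than $0$ and $A$.
\end{theorem}

\begin{proof}
An ideal meets a C*-subalgebra nontrivially as soon as the quotient map fails to be isometric on that subalgebra. Note also that a nonzero ideal $J$ of $\widetilde B$ contains a positive element $b$ with $qE(b)q\ge3q$ for some nonzero projection $q\in M$. Then $\|ba\|\ge\|a^*ba\|\ge3$ for all $a\in qM$ of norm one.

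(i)$\Rightarrow$(ii). Let $J$, $b$ and $q$ be as above. Take $0\neq f\le q$ and $b_0\in B$ with $\|(b-b_0)f\|<\frac12$. Take $a\in A$ of norm one with $(1-f)a$ very small. Then $\|ba\|>2$ and $\|ba-b_0a\|<1$. So $b_0a\in B$ has norm greater than its distance to $J$. Hence $J\cap B\ne0$, and $J\cap A\neq0$ by~(i).

(ii)$\Rightarrow$(i). Let $J\ne0$ be an ideal of $B$. The ideal it generates in $\widetilde B$ contains a nonzero projection $q\in M$. So $\|q-\sum x_i^*b_iy_i\|<\frac14$ for some $b_i\in J$ and $x_i,y_i\in\widetilde B$. Applying Lemma~\ref{lem:local} to the $x_i$ and $y_i$ gives $0\neq f\le q$ and $b\in J$ with $\|f-fbf\|<\frac12$. For $a\in A$ of norm one with $(1-f)a$ very small, we get $\|a^*a-a^*ba\|<1$. So $J\cap A\ne0$.

(iii)$\Rightarrow$(ii). Let $J$, $b$ and $q$ be as in the first paragraph. Take $0\neq f\le q$ and $v\in P$ with $\|fbf-vf\|<1$. Take $k\in M$ with $k^*k=f$ and $kk^*=c(f)$. Then $\|kbk^*-vc(f)\|<1$, while $\|kbk^*\|\ge3$. So the invariant ideal $J\cap P$ is nonzero, and it meets $Z$ nontrivially.

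(ii)$\Rightarrow$(iii). Let $K\ne0$ be an invariant ideal of $P$. By \eqref{eq:Ad} the closed span of $\widetilde BK$ is an ideal. So it contains a nonzero projection $q\in M$, and $\|q-\sum b_iv_i\|<\frac12$ for some $b_i\in\widetilde B$ and $v_i\in K$. Applying Lemma~\ref{lem:local} to the $b_i$ gives $0\neq f\le q$ and $v\in K$ with $\|f-vf\|<1$. Conjugating by $k$ as before gives $\|c(f)-vc(f)\|<1$. So $c(f)\in K$.

For the last assertion, an ideal of $B$ meets $A$ in an invariant ideal, and it equals $B$ if it contains $A$. Conversely, if $J\subseteq A$ is invariant, then $\ov{JB}$ is an ideal of $B$. An approximate unit of $J$ shows that $\ov{JB}\cap A=J$.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:class} and~\ref{thm:model} give a precise form to the view of Fell bundles proposed in \cite{BE}. Up to meager sets and stabilization, the non-commutative unit space is the quotient of a totally disconnected space by an étale equivalence relation with an AF C*-algebra. In the antiliminal case the whole bundle is then determined by commutative data, namely the action on the center and the equivariant twist $(\NN,L)$.

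These are statements about completions. They do not give the original C*-algebra a Cartan subalgebra, and Theorem~\ref{thm:unique} shows that K-theory, traces and nuclearity are all lost in the completion. The detection of ideals survives, by Theorem~\ref{thm:ideals}. That theorem reduces the simplicity problem to the invariant ideals of a twisted group bundle. It does not describe those ideals, a task which includes deciding the simplicity of reduced twisted group C*-algebras.

\end{document}
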